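\documentclass[a4paper,10pt]{amsart}

\usepackage{enumerate}
\usepackage{amsmath, amsfonts, amssymb, amsthm}
\usepackage[height=22.5cm, width=16cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\numberwithin{equation}{section}

\newcommand{\mbb}[1]{\mathbb{#1}}
\newcommand{\lie}[1]{{\mathfrak{#1}}}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\pos}{\mathcal{P}}

\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Lie}{Lie}

\title{$q$--completeness of Siegel and orthogonal modular varieties}
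\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Levi form of exhaustion functions on non-compact arithmetic
quotients of Hermitian symmetric domains. The main result is that the moduli
space $\mathcal{A}_g$ of principally polarized Abelian varieties, and every
Hilbert--Siegel modular variety, has a smooth exhaustion function which is
strictly subharmonic along all minimal discs. It follows that $\mathcal{A}_g$ is
$q$--complete for $q=g(g-1)/2$ and for no smaller $q$. On every quotient of
rational rank at least two we construct an exhaustion function with two positive
Levi eigenvalues, which is optimal for orthogonal modular varieties. We conclude
with applications to Dolbeault cohomology, to the topology of subvarieties, and
to Levi-flat hypersurfaces.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be an adjoint $\mbb{Q}$--simple algebraic group of rational rank
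$r\geq1$ whose symmetric space $D$ is Hermitian of complex dimension $n$. Let
$\Gamma$ be an arithmetic group, by which we mean a group of automorphisms of
$\lie{g}_\mbb{Q}=\Lie(G)$ that is commensurable with the stabilizer of a lattice
and acts holomorphically on $D$. The quotient $X=\Gamma\backslash D$ is not
compact. We denote by $\kappa(\Gamma)$ the largest integer $k$ for which $X$ has
a smooth exhaustion function whose Levi form has at least $k$ positive
eigenvalues at every point. Thus $n-\kappa(\Gamma)$ is the least $q$ such that
$X$ is $q$--complete, where Stein manifolds count as $0$--complete. This paper is
concerned with the determination of $\kappa(\Gamma)$.

The concavity of $X$ is a classical subject, which began with the work of
Andreotti and Grauert on the Siegel modular group (\cite{AG1}, see
also~\cite{Bo2}). Less is known about its convexity. A theorem of Greene and Wu
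(\cite{GW}) on arbitrary open manifolds gives $\kappa(\Gamma)\geq1$, and Borel--Serre
duality (\cite{BS}) implies $\kappa(\Gamma)\leq r$. Apart from low-dimensional
cases, we are not aware of a better lower bound.

In the case that $X=\mathcal{A}_g$ we have $n=g(g+1)/2$ and $r=g$, and the
distance of $X$ from being affine has been measured in several ways. Compact
subvarieties have codimension at least $g$ (\cite{vdG}, improved in~\cite{KS}),
and their maximal dimension was found in~\cite{GMST}. Grushevsky asked for the
cohomological dimension of $\mathcal{A}_g$ (\cite{Gr}), and Atyam conjectured
that it is $g(g-1)/2$ (\cite{At}). Fan proved the bound $n-2$ for algebraic
coherent sheaves on $\mathcal{A}_g$, $g\geq2$, and conjectured the bound $n-r$
for all $X$ (\cite{Fan}). The equality $\kappa(\Gamma)=r$ is the geometric
counterpart of these conjectures. It asks for a function, which cohomology
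vanishing does not supply. It does not formally imply the algebraic statements
either (compare Chapter~VI in~\cite{Har}), and we do not treat those here. For
the moduli space of curves, Mondello has used exhaustion functions with
controlled Levi form to bound the Dolbeault cohomological dimension
(\cite{Mon}).

We prove $\kappa(\Gamma)=r$ for the symplectic groups over totally real fields, in
every genus and at every level (Theorem~\ref{Symplectic}). In particular
$\mathcal{A}_g$ is $q$--complete exactly for $q\geq g(g-1)/2$. For arbitrary $G$
with $r\geq2$ we prove $\kappa(\Gamma)\geq2$ (Theorem~\ref{RankTwo}). Hence
$\kappa(\Gamma)=r$ also holds whenever $r\leq2$, which covers all non-compact
orthogonal modular varieties. We do not know whether equality holds for the
remaining groups of rank $r\geq3$.

As in Ash's well-rounded retract (\cite{Ash}) and in~\cite{Mon}, our functions
are assembled from lengths of short vectors. The obstacle is that the condition
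of having $k$ positive Levi eigenvalues is stable neither under sums nor under
smoothing of maxima (compare~\cite{DF}). For the symplectic group we replace it
by a stronger condition which is convex, namely positivity on all tangent vectors
of rank one. These form a $g$--dimensional cone, and therefore the new condition
forces $g$ positive eigenvalues. The height function of a cusp does not satisfy
it. However, on vectors of rank one the Levi form of the height factors into a
contribution normal to the horospheres and a contribution from the boundary
component (Lemma~\ref{Identity}). This allows us to correct the height by an
arbitrarily small multiple of a function on the boundary component, and to argue
by induction on $g$ (Theorem~\ref{MinimalDiscs}).

Section~2 contains the upper bound and a gluing theorem, which is used in the
constructions of Sections~3 and~4. In Section~5 we determine the cohomological
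dimension for analytic coherent sheaves and bound the homotopy dimension of
closed analytic subsets. We also show that for $r\geq2$ there is no compact
Levi-flat hypersurface in $X$, and that $\mathcal{A}_g$ contains no compact curve
along which the Kodaira--Spencer map has rank one.

\subsection*{Notation}

The Levi form of a smooth real function $\varphi$ is
$L(\varphi)(\xi)=\sum\varphi_{z_j\bar z_k}\xi_j\bar\xi_k$. For $s\in\mbb{R}$ we
put $L_s(\varphi):=L(\varphi)+s\abs{\partial\varphi}^2$. If $\chi'>0$, then
\begin{equation}\label{Chain}
L(\chi\circ\varphi)=\chi'(\varphi)L_s(\varphi)\quad\text{with }
s=\chi''(\varphi)/\chi'(\varphi).
\end{equation}
A $\Gamma$--exhaustion is a continuous $\Gamma$--invariant function on $D$ whose
sublevel sets are compact modulo $\Gamma$. Smoothness and Levi forms always refer
to $D$, so that $\Gamma$ may have torsion.

\section{Exhaustion Functions on Arithmetic Quotients}

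\subsection{The upper bound}

A complex manifold of dimension $n$ is called $q$--complete if it has a smooth
exhaustion function whose Levi form has everywhere at least $n-q$ positive
eigenvalues. (In the numbering of~\cite{AG2} this is $(q+1)$--completeness.) We
use the following theorem from~\cite{AG2}.

\begin{thm}[Andreotti, Grauert]\label{AG}
On a $q$--complete manifold the cohomology of every coherent analytic sheaf
vanishes in all degrees larger than $q$.
\end{thm}

The next proposition is a standard consequence of~\cite{BS}. The reduction
modulo a prime in its proof goes back to~\cite{LS}.

\begin{prop}\label{UpperBound}
There are a torsion-free subgroup $\Gamma'\subset\Gamma$ of finite index and
integers $a\geq0$, $b\geq n-r$ such that
$H^b(\Gamma'\backslash D,\Omega^a)\not=0$. Consequently, $\kappa(\Gamma)\leq r$.
\end{prop}

\begin{proof}
Let $\St$ be the reduced homology in degree $r-1$ of the rational Tits building,
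with complex coefficients. It is a subspace of the vector space freely generated
by the minimal parabolic $\mbb{Q}$--subgroups, and an apartment gives a non-zero
element $\sum\pm P_i\in\St$ with distinct $P_i$. Fix a $\Gamma$--stable lattice
$\lie{g}_\mbb{Z}$. For a large prime $p$ the reductions of the lattices
$\Lie(P_i)\cap\lie{g}_\mbb{Z}$ modulo $p$ are distinct. Let $\Gamma'$ consist of
the elements of $\Gamma\cap G(\mbb{R})^0$ which act trivially on
$\lie{g}_\mbb{Z}/p\lie{g}_\mbb{Z}$. Then $\Gamma'$ is torsion-free and the $P_i$
are pairwise inequivalent under $\Gamma'$. Thus the space of coinvariants
$\St_{\Gamma'}$ is non-zero.

Since $X':=\Gamma'\backslash D$ is orientable, Borel--Serre duality gives
$H^{2n-r}(X',\mbb{C})\cong\St_{\Gamma'}$. By the spectral sequence of the
holomorphic de Rham complex we have $H^b(X',\Omega^a)\not=0$ for some $a\leq n$
with $a+b=2n-r$. A $\Gamma$--exhaustion is a $\Gamma'$--exhaustion, so
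Theorem~\ref{AG} yields $n-r\leq b\leq n-\kappa(\Gamma)$.
\end{proof}

\subsection{Height systems}

We now formalize the data from which our functions are built.

\begin{defn}
A height system is a family $(y_j)_{j\in J}$ of smooth positive functions on $D$,
indexed by a $\Gamma$--set $J$, such that $y_{\gamma j}(\gamma x)=y_j(x)$ and the
following conditions hold.
\begin{enumerate}[(H1)]
\item For $K\subset D$ compact and $c>0$, only finitely many $j$ satisfy
$\max_Ky_j\geq c$.
\item The function $m:=\max_jy_j$ is a $\Gamma$--exhaustion.
\end{enumerate}
We say that $j$ is relevant at $x$ if $y_j(x)\geq m(x)/2$.
\end{defn}

By (H1) the function $m$ is well-defined and continuous, and by (H2) it has a
minimum $m_0>0$. Only finitely many indices are relevant at the points of a given
compact set.

\begin{defn}
A positivity condition is a $\Gamma$--invariant open subset $\pos$ of the bundle
of Hermitian forms on $T^{1,0}D$ such that $Q\in\pos$, $c>0$ and $Q'\geq cQ$
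imply $Q'\in\pos$.
\end{defn}

We do not require $\pos$ to be convex. For example, the forms with at least $k$
positive eigenvalues constitute a positivity condition.

\subsection{The gluing theorem}

We recall the regularized maximum from Lemma~I.5.18 in~\cite{Dem}. Let
$\vartheta\geq0$ be a smooth even function with support in $[-1,1]$ and integral
one, and put
\begin{equation*}
M(a_1,\dotsc,a_N):=\int_{\mbb{R}^N}\max_j(a_j+h_j)\prod_j\vartheta(h_j)\,dh.
\end{equation*}
This function is smooth, symmetric, convex and non-decreasing in each variable.
It satisfies $M\geq\max a_j$ and $\sum\partial_jM=1$. If
$a_j\leq\max_ia_i-2$, then $\partial_jM=0$ and the variable $a_j$ may be omitted
without changing $M$.

\begin{thm}\label{Gluing}
Let $(y_j)$ be a height system, let $\pos$ be a positivity condition, and let
$w_j\geq0$ be smooth functions with $w_{\gamma j}(\gamma x)=w_j(x)$. Suppose that
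for every compact $K\subset D$ there is $\delta_K>0$ with the following property.
If $0<\delta\leq\delta_K$, if $I$ is a non-empty set of indices relevant at
$x\in K$, and if $p_j>0$ for $j\in I$, then
\begin{equation}\label{Hyp}
\sum_{j\in I}p_jL_s(y_j+\delta w_j)(x)\in\pos\quad\text{for some $s$.}
\end{equation}
Then there is a smooth $\Gamma$--exhaustion $\Phi$ with $L(\Phi)(x)\in\pos$ for
all $x\in D$.
\end{thm}

\begin{proof}
{\bf(1)} For each integer $T\geq m_0$ choose a compact set $K_T$ with
$\Gamma K_T=\{m\leq T\}$, and $b_T>0$ such that $w_j(x)\leq b_T$ whenever
$m(x)\leq T$ and $j$ is relevant at $x$. Choose a smooth non-increasing function
$\delta\colon\mbb{R}\to(0,\infty)$ such that
\begin{equation*}
\delta\bigl((T-1)/2\bigr)\leq\min\bigl\{\delta_{K_T},m_0/(4b_T)\bigr\}
\quad\text{for all such $T$.}
\end{equation*}
The function $t\mapsto t-\delta(t)w_j(x)$ has derivative at least one. Hence the
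equation
\begin{equation}\label{Implicit}
t_j=y_j+\delta(t_j)w_j
\end{equation}
defines a smooth function $t_j\geq y_j$ on $D$. If $j$ is relevant at $x$ and
$T=\lceil m(x)\rceil$, then $t_j(x)\geq(T-1)/2$, and therefore
$t_j(x)\leq y_j(x)+m_0/4$. Let $t(x)\geq m(x)$ be the maximum of the $t_j(x)$ over
the indices relevant at $x$. For these indices we obtain
\begin{equation}\label{Gap}
y_j(x)\leq\tfrac23m(x)\quad\Longrightarrow\quad t_j(x)\leq t(x)-m_0/12.
\end{equation}
Given $x_0$, let $J_0:=\{j;\ y_j(x_0)>\frac35m(x_0)\}$. Near $x_0$ all $j\in J_0$
are relevant, and every other relevant index satisfies $y_j\leq\frac23m$. Thus
$t=\max_{j\in J_0}t_j$ near $x_0$, and $t$ is continuous.

{\bf(2)} Let $I$ be a non-empty set of indices relevant at $x$ such that
$t_j(x)=t(x)$ for $j\in I$, and let $p_j>0$. We claim that
$\sum_Ip_jL_s(t_j)(x)\in\pos$ for some $s$. Write $\delta,\delta',\delta''$ for
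the values at $t(x)$, and put $u_j:=y_j+\delta w_j$ and
$c_j:=1-\delta'w_j(x)\geq1$. Differentiating~\eqref{Implicit} we get at $x$
\begin{equation*}
c_j\partial t_j=\partial u_j,\qquad
c_jL(t_j)=L(u_j)+2\delta'\re\bigl(\partial w_j\,\overline{\partial t_j}\bigr)
+\delta''w_j\abs{\partial t_j}^2.
\end{equation*}
Hence for every $s$ and every $\varepsilon>0$ there is $s'$ such that
$c_jL_{s'}(t_j)\geq L_s(u_j)-\varepsilon\abs{\,\cdot\,}^2$ at $x$. Since
$\delta\leq\delta_{K_T}$ for $T=\lceil m(x)\rceil$, we may apply~\eqref{Hyp} with
the weights $p_j/c_j$. The claim follows because $\pos$ is open.

{\bf(3)} For each $T$ there are $s_T>0$ and $0<\varepsilon_T\leq m_0/12$ such that
\begin{equation}\label{Uniform}
\sum p_jL_{s_T}(t_j)(x)\in\pos
\end{equation}
whenever $m(x)\leq T$ and $(p_j)$ is a probability vector supported on the
relevant indices with $t_j(x)\geq t(x)-\varepsilon_T$. Otherwise we find
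counterexamples $(x_\nu,p^\nu)$ with $x_\nu\in K_T$ for $s_T=\nu$ and
$\varepsilon_T=1/\nu$. Only finitely many indices are involved, so we may assume
that $(x_\nu,p^\nu)\to(x,p)$. The limit is of the type considered in~(2), and
hence $\sum p_jL_s(t_j)(x)\in\pos$ for some $s$. By openness the same holds for
$(x_\nu,p^\nu)$ if $\nu$ is large. For $\nu\geq s$ this is a contradiction.

{\bf(4)} Choose a smooth function $\chi$ on $\mbb{R}$ with $\chi'>0$ such that,
for every $T$, we have $\chi'\geq2/\varepsilon_T$ and $\chi''\geq s_T\chi'$ on
$[(T-1)/2,\infty)$. This is possible since each bounded interval meets only
finitely many of these half-lines. Define
\begin{equation*}
\Phi(x):=M\bigl((\chi(t_j(x)))_{j\text{ relevant at }x}\bigr).
\end{equation*}
The function $\Phi$ is $\Gamma$--invariant and satisfies $\Phi\geq\chi\circ m$. Put
$T=\lceil m(x)\rceil$. A relevant index with $t_j(x)\leq t(x)-\varepsilon_T$
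satisfies $\chi(t_j(x))\leq\chi(t(x))-2$ and may be omitted. By~\eqref{Gap} we can
therefore use the fixed index set $J_0$ near any given $x_0$. Thus $\Phi$ is a
smooth $\Gamma$--exhaustion. Convexity of $M$ and~\eqref{Chain} give
\begin{equation*}
L(\Phi)\geq\sum_j\partial_jM\cdot L(\chi\circ t_j)
\geq\sum_j\partial_jM\cdot\chi'(t_j)L_{s_T}(t_j)
\end{equation*}
at $x$. The coefficients are non-negative, not all zero, and vanish unless
$t_j(x)\geq t(x)-\varepsilon_T$. Now~\eqref{Uniform} shows $L(\Phi)(x)\in\pos$.
\end{proof}

\section{Siegel and Hilbert--Siegel Modular Varieties}

\subsection{Minimal vectors}

Let $\mbb{H}_g$ be the space of complex symmetric $(g\times g)$--matrices $\tau$
with $Y:=\im\tau>0$. Its tangent vectors are symmetric matrices $\xi$, on which
the symplectic group acts by substitutions $\xi\mapsto A\xi A^t$. The rank of
$\xi$ and the norm given by $\abs{\xi}^2=\tr(Y^{-1}\xi Y^{-1}\bar\xi)$ are
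invariant.

\begin{defn}
A tangent vector of $\mbb{H}_g^d$ is called minimal if it is tangent to one of the
$d$ factors and has rank one there, i.\,e.\ is of the form $aa^t$ with
$a\in\mbb{C}^g\setminus\{0\}$.
\end{defn}

These are the tangent vectors of the minimal discs in the sense of~\cite{Mok}, and
they are preserved by $\Aut(\mbb{H}_g^d)$. We write $\pos_{\min}$ for the set of
Hermitian forms which are positive on all minimal vectors. The minimal unit
vectors at a point form a compact set. Hence $\pos_{\min}$ is a positivity
condition, and it is closed under sums.

\begin{lem}\label{Veronese}
Every form in $\pos_{\min}$ has at least $g$ positive eigenvalues.
\end{lem}

\begin{proof}
Restrict the form to the first factor, and let $N$ be a subspace of maximal
dimension on which this restriction is negative semi-definite. Then $\mbb{P}(N)$
does not meet the Veronese variety $\{[aa^t]\}$, which has dimension $g-1$.
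Therefore $N$ has codimension at least $g$.
\end{proof}

\subsection{The Levi form of a height function}

Let $W$ be a real symplectic vector space of dimension $2g$, and let $D(W)$ be its
Siegel space. A point of $D(W)$ is a positive Lagrangian subspace of $W^\mbb{C}$
and defines a Euclidean norm on $W$, the Hodge norm. After the choice of a
symplectic basis we have $W=\mbb{R}^g\oplus\mbb{R}^g$ and $D(W)=\mbb{H}_g$. The
Lagrangian belonging to $\tau$ is $\{(-\tau b,b);\ b\in\mbb{C}^g\}$, and
\begin{equation*}
\norm{(a,b)}_\tau^2=(a+\bar\tau b)^tY^{-1}(a+\tau b).
\end{equation*}
For $v\in W\setminus\{0\}$ we put $y_v(\tau):=\norm{v}_\tau^{-2}$. Intersecting a
Lagrangian with $(v^\perp)^\mbb{C}$ and reducing modulo $v$ defines a holomorphic
map $\pi_v\colon D(W)\to D(v^\perp/\mbb{R}v)$. Both constructions are equivariant.
For $v=(e_1,0)$ we obtain
\begin{equation}\label{Coordinates}
y_v=Y_{11}-\eta^t(Y')^{-1}\eta\quad\text{and}\quad\pi_v(\tau)=\tau',
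\end{equation}
where $\tau'$ arises from $\tau$ by deleting the first row and column,
$Y'=\im\tau'$, and $\eta=(Y_{21},\dotsc,Y_{g1})^t$.

From now on let $F$ be a totally real number field of degree $d$, and let $V$ be a
symplectic $F$--vector space of dimension $2g$. We put
$D(V):=\prod_\sigma D(V_\sigma)\cong\mbb{H}_g^d$, where $\sigma$ runs through the
real embeddings of $F$ and $V_\sigma=V\otimes_{F,\sigma}\mbb{R}$. For a non-zero
vector $v$ in an $F$--line $\ell\subset V$ we define
\begin{equation*}
y_v:=\prod_\sigma y_{\sigma(v)}\quad\text{and}\quad
\pi_\ell:=(\pi_{\sigma(v)})_\sigma\colon D(V)\to D(\ell^\perp/\ell).
\end{equation*}
If $g=1$, the target of $\pi_\ell$ is a point. The whole construction rests on the
following identity.

\begin{lem}\label{Identity}
Let $\xi$ be a minimal vector. Then $\xi':=d\pi_\ell(\xi)$ is minimal or zero, and
we have
\begin{equation*}
L(y_v)(\xi)=-\abs{\partial y_v(\xi)}\,\abs{\xi'}\quad\text{and}\quad
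\abs{\xi}=2\abs{\partial y_v(\xi)}/y_v+\abs{\xi'}.
\end{equation*}
\end{lem}

\begin{proof}
Both equations are unaffected if $y_v$ is multiplied by a positive constant. Since
$\xi$ is tangent to a single factor, it suffices to consider one real symplectic
space $W$. The stabilizer ${\rm U}(g)$ of a point acts transitively on the unit
sphere of $W$. Hence we may assume $\tau=iI_g$ and $v=(e_1,0)$. Write $\xi=aa^t$
with $a=(a_1,a')$. From~\eqref{Coordinates} we get
\begin{equation*}
y_v(\tau+\zeta\xi)=1+\im(\zeta a_1^2)-\sum_{j=2}^g\bigl(\im(\zeta a_1a_j)\bigr)^2
+O\bigl(\abs{\zeta}^3\bigr).
\end{equation*}
Therefore $\abs{\partial y_v(\xi)}=\frac12\abs{a_1}^2$ and
$L(y_v)(\xi)=-\frac12\abs{a_1}^2\abs{a'}^2$. Moreover, we have $\xi'=a'(a')^t$,
$\abs{\xi'}=\abs{a'}^2$ and $\abs{\xi}=\abs{a_1}^2+\abs{a'}^2$.
\end{proof}

\begin{prop}\label{Correction}
Let $f$ be a smooth function on $D(\ell^\perp/\ell)$ such that
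\begin{equation}\label{Strong}
L(f)(\xi')>\abs{\partial f(\xi')}\,\abs{\xi'}\quad\text{for all minimal vectors
$\xi'$.}
\end{equation}
Then for every $\delta>0$ and every $x\in D(V)$ we have
$L_s(y_v+\delta f\circ\pi_\ell)(x)\in\pos_{\min}$ for all large $s$.
\end{prop}

\begin{proof}
Put $u:=y_v+\delta f\circ\pi_\ell$. By compactness of the set of minimal unit
vectors at $x$, it is enough to show $L(u)(\xi)>0$ for minimal $\xi$ with
$\partial u(\xi)=0$. For such a vector we have
$\abs{\partial y_v(\xi)}=\delta\abs{\partial f(\xi')}$. If $\xi'$ were zero, the
second equation in Lemma~\ref{Identity} would give $\xi=0$. Hence $\xi'$ is
minimal, and the first equation yields
\begin{equation*}
L(u)(\xi)=\delta\bigl(L(f)(\xi')-\abs{\partial f(\xi')}\,\abs{\xi'}\bigr)>0.
\qedhere
\end{equation*}
\end{proof}

\subsection{Heights of rational lines}

Let $\Lambda\subset V$ be an $\mathcal{O}_F$--lattice, and let $\Gamma(\Lambda)$ be
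its stabilizer in $\Sp(V)$. We have $y_{\lambda v}=N_{F/\mbb{Q}}(\lambda)^{-2}y_v$
for $\lambda\in F^*$. Consequently, for each $F$--line $\ell$ there is a vector
$v\in\ell\cap\Lambda\setminus\{0\}$ for which $y_v$ is largest, simultaneously at
all points. We denote this function by $y_\ell$.

\begin{lem}\label{Heights}
The functions $y_\ell$ form a height system for $\Gamma(\Lambda)$.
\end{lem}

\begin{proof}
Equivariance is clear. For $x\in D(V)$ let $\norm{\,\cdot\,}_x$ be the orthogonal
sum of the Hodge norms on $V_\mbb{R}=\bigoplus V_\sigma$. By Dirichlet's unit
theorem there is a constant $C$ such that for all $v\not=0$ and all $x$ some unit
$\epsilon$ satisfies $\norm{\epsilon v}_x^2\leq Cy_v(x)^{-1/d}$. Thus a line with
$\max_Ky_\ell\geq c$ contains a non-zero vector of $\Lambda$ in a bounded set which
depends only on $K$ and $c$. This proves (H1).

If $m(x)\leq T$, the inequality of arithmetic and geometric means gives
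$\norm{v}_x^2\geq dT^{-1/d}$ for all $v\in\Lambda\setminus\{0\}$. Write $x=hx_0$
with $h\in\Sp(V_\mbb{R})$. By Mahler's criterion the lattices $h^{-1}\Lambda$ stay
in a compact set. Since the symplectic group is semi-simple, the map from
$\Gamma(\Lambda)\backslash\Sp(V_\mbb{R})$ to the space of lattices is proper
(\S8 in~\cite{Bo1}). Hence (H2) holds.
\end{proof}

\subsection{The exhaustion function}

We can now prove the main results.

\begin{thm}\label{MinimalDiscs}
Let $\Gamma\subset\Aut(\mbb{H}_g^d)$ be commensurable with the image of
$\Sp_{2g}(\mathcal{O}_F)$. Then there is a smooth $\Gamma$--exhaustion $\Phi$ of
$\mbb{H}_g^d$ such that $L(\Phi)(\xi)>0$ for every minimal vector $\xi$.
\end{thm}

\begin{proof}
We first treat the groups $\Gamma(\Lambda)$, for all $V$ and $\Lambda$, by
induction on $g$. For a line $\ell$ let $\Lambda_\ell$ be the image of
$\Lambda\cap\ell^\perp$ in $\ell^\perp/\ell$. The stabilizer of $\ell$ in
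$\Gamma(\Lambda)$ acts on $\ell^\perp/\ell$ through a subgroup of
$\Gamma(\Lambda_\ell)$.

We claim that there is a smooth $\Gamma(\Lambda_\ell)$--invariant function
$f_\ell\geq0$ on $D(\ell^\perp/\ell)$ which satisfies~\eqref{Strong}. If $g=1$, we
take $f_\ell=0$. If $g\geq2$, the induction hypothesis provides a smooth
$\Gamma(\Lambda_\ell)$--exhaustion $\varphi$ with Levi form in $\pos_{\min}$. On
each set $\{\varphi\leq T\}$ we have $L(\varphi)(\xi')\geq c_T\abs{\xi'}^2$ for
minimal $\xi'$, with a constant $c_T>0$. For $s\geq1/c_T$ it follows that
\begin{equation*}
L_s(\varphi)(\xi')\geq c_T\abs{\xi'}^2+c_T^{-1}\abs{\partial\varphi(\xi')}^2
>\abs{\partial\varphi(\xi')}\,\abs{\xi'}.
\end{equation*}
By~\eqref{Chain} the function $f_\ell:=\chi\circ\varphi$ satisfies~\eqref{Strong} if
$\chi\geq0$, $\chi'>0$, and $\chi''/\chi'$ grows fast enough. This proves the
claim.

We choose $f_\ell$ for one line in each $\Gamma(\Lambda)$--orbit and transport it
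to the other lines of the orbit. This is consistent because $f_\ell$ is invariant
under the stabilizer of $\ell$. Then $w_\ell:=f_\ell\circ\pi_\ell$ is an
equivariant family. By Proposition~\ref{Correction} each summand in~\eqref{Hyp}
lies in $\pos_{\min}$ for large $s$, and hence so does the sum. In view of
Lemma~\ref{Heights}, Theorem~\ref{Gluing} yields a function $\Phi$ as required for
$\Gamma(\Lambda)$.

For general $\Gamma$, choose a normal subgroup $\Gamma_0\subset\Gamma$ of finite
index which is contained in the image of $\Sp_{2g}(\mathcal{O}_F)$. Let $\Phi_0$ be
the function just constructed for the latter group. Then
$\sum_{\gamma\in\Gamma_0\backslash\Gamma}\Phi_0\circ\gamma$ is a smooth
$\Gamma$--exhaustion, and its Levi form lies in $\pos_{\min}$.
\end{proof}

The group $\Sp_{2g}$ over $F$ has rational rank $g$. Combining
Theorem~\ref{MinimalDiscs} with Lemma~\ref{Veronese} and
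Proposition~\ref{UpperBound}, we arrive at the following result.

\begin{thm}\label{Symplectic}
For every arithmetic group $\Gamma$ commensurable with the image of
$\Sp_{2g}(\mathcal{O}_F)$ we have $\kappa(\Gamma)=g$. Thus
$\Gamma\backslash\mbb{H}_g^d$ is $q$--complete if and only if
$q\geq dg(g+1)/2-g$. In particular, $\mathcal{A}_g$ and all its level covers are
$q$--complete if and only if $q\geq g(g-1)/2$.
\end{thm}

\section{Quotients of Rational Rank at Least Two}

\subsection{The largest rational boundary components}

In this section $G$ is arbitrary with $r\geq2$. We equip $D$ with the metric
induced by the Killing form $B$, and identify $T_xD$ with the space $\lie{p}_x$ in
the Cartan decomposition at $x$. We also identify $T_xD$ with $T^{1,0}_xD$, and
write $i$ for its complex structure.

We review the structure theory that we need from~\cite{BB} and Chapter~III
of~\cite{AMRT}. The rational root system is of type $C_r$ or $BC_r$, with highest
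root $2\epsilon_1$. The coefficient of $\epsilon_1$ defines a grading
$\lie{g}=\lie{g}_{-2}\oplus\dotsb\oplus\lie{g}_2$. The normalizer $P_0$ of
$\lie{g}_2$ is a maximal parabolic $\mbb{Q}$--subgroup, with Lie algebra
$\lie{g}_0\oplus\lie{g}_1\oplus\lie{g}_2$. Let $J$ be the $\Gamma$--set of all
$G(\mbb{Q})$--conjugates of $P_0$. For $P\in J$ and $x\in D$ there is a unique
conjugate of this grading whose non-negative part is $\Lie(P)$ and whose grading
element $Z_P(x)$ lies in $\lie{p}_x$. Using this grading, we have the following
facts.
\begin{enumerate}[(a)]
\item The group $P$ is the normalizer of a rational boundary component $F_P$. The
stabilizer $\Gamma_P$ acts on $F_P$ through an arithmetic group of rational rank
$r-1$. In particular, $\Gamma_P\backslash F_P$ is not compact.
\item There is a canonical equivariant holomorphic projection
$\pi_P\colon D\to F_P$.
\item There is an orthogonal splitting
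$\lie{g}_0\cap\lie{p}_x=\lie{p}_h\oplus\lie{p}_l$ with $Z_P(x)\in\lie{p}_l$. Here
$\lie{p}_h$ is a complex subspace, while $i\lie{p}_l$ is orthogonal to
$\lie{g}_0\cap\lie{p}_x$. The map $d\pi_P$ sends $\lie{p}_h$ isometrically onto the
tangent space of $F_P$, for a suitable invariant K\"ahler metric on $F_P$.
\end{enumerate}
We write $E_P(x):=\lie{p}_h$. By~(c) it is the kernel of the linear map
\begin{equation}\label{Kernel}
S_Z\colon v\mapsto\bigl([Z,v],[Z,iv]\bigr),\qquad Z=Z_P(x).
\end{equation}

Fix a $\Gamma$--stable lattice $\lie{g}_\mbb{Z}$. The summand $\lie{g}_2$ depends
only on $P$ and is rational. Let $e_P$ be a generator of the top exterior power of
$\lie{g}_2\cap\lie{g}_\mbb{Z}$, and put $y_P(x):=\norm{e_P}_x^{-1}$, where the norm
is induced by $B$ and the Cartan involution at $x$.

\begin{lem}\label{GeneralHeights}
\begin{enumerate}[(1)]
\item The functions $y_P$, $P\in J$, form a height system.
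\item The gradient of $y_P$ at $x$ is a positive multiple of $Z_P(x)$.
\item The space $E_P(x)$ is contained in the kernel of $\partial y_P$ and in the
null space of $L(y_P)$.
\end{enumerate}
\end{lem}

\begin{proof}
The vectors $e_P$ are distinct points of a lattice, which gives (H1). By reduction
theory (\cite{Bo1}), finitely many $G(\mbb{Q})$--translates of a Siegel set cover
$D$ modulo $\Gamma$. On each of them one of the functions $y_P$ is comparable to a
positive power of $2\epsilon_1(a)$, where $a$ is the component in the split torus
and roots are viewed as characters. The simple roots are bounded from below on a
Siegel set, and all of them occur in the highest root. Hence $y_P\leq T$ defines a
relatively compact subset of that translate, and (H2) follows.

An element $v\in\lie{p}_x$ acts symmetrically on the exterior algebra of
$\lie{g}$. If $e_P=\sum e_\lambda$ is the decomposition into eigenvectors, then
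along the geodesic $\exp(tv)x$ we have
\begin{equation*}
\log y_P=-\tfrac12\log\sum_\lambda\norm{e_\lambda}_x^2e^{-2t\lambda}.
\end{equation*}
The first derivative at $t=0$ is the trace of $\ad(v_0)$ on $\lie{g}_2$, where
$v_0$ is the component of $v$ in $\lie{g}_0$. This trace and $B(Z_P(x),v_0)$ are
both differentials of non-trivial rational characters of $P$, and both are
positive at $Z_P(x)$. As $P$ is maximal, they are positively proportional. This
proves~(2).

The second derivative is non-positive. It vanishes if $e_P$ is an eigenvector of
$v$, in particular if $v\in E_P(x)$. Since $D$ is K\"ahler, the Levi form at $v$
is a positive multiple of the sum of the Hessians at $v$ and $iv$. Thus
$L(\log y_P)$ is negative semi-definite and vanishes on $E_P(x)$, so that $E_P(x)$
lies in its null space. By~(2) and~(c) the form $\partial y_P$ vanishes on
$E_P(x)$. Now~(3) follows from $L(y_P)=y_PL_1(\log y_P)$.
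\end{proof}

\subsection{Two positive eigenvalues}

The condition to be verified is no longer convex. We use instead that the null
space $E_P(x)$ is determined by the complex line through the gradient of $y_P$.

\begin{thm}\label{RankTwo}
If $r\geq2$, then $\kappa(\Gamma)\geq2$. Consequently, $\kappa(\Gamma)=r$ holds
whenever $r\leq2$.
\end{thm}

\begin{proof}
By~\cite{GW} every connected non-compact Riemannian manifold has a smooth strictly
subharmonic exhaustion function. We apply this to the quotient of $F_P$ by a
torsion-free normal subgroup of finite index in the image of $\Gamma_P$, and sum
over the finite quotient group. In view of~(a) we obtain a
$\Gamma_P$--invariant strictly subharmonic function $f_P\geq0$ on $F_P$. We choose
these functions equivariantly in $P$ and put $w_P:=f_P\circ\pi_P$. By~(c) the
trace of $L(w_P)$ on $E_P(x)$ is positive.

Let $\pos$ be the set of forms with at least two positive eigenvalues. We verify
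the hypothesis of Theorem~\ref{Gluing}. Fix a compact set $K$. Only finitely many
$P$ are relevant at points of $K$, so all constants below can be chosen to depend
only on $K$. Let $x\in K$, $I$ and $(p_P)$ be as in that theorem, and put
$u_P:=y_P+\delta w_P$. For small $\delta$ the covectors $\partial u_P(x)$ are
non-zero. If they span a space of dimension at least two, then
$\sum p_P\abs{\partial u_P}^2$ is positive definite on some plane,
and~\eqref{Hyp} holds for large $s$.

Otherwise the $\partial u_P(x)$, $P\in I$, have a common kernel $H$. By
Lemma~\ref{GeneralHeights}(2) each of the complex lines through the vectors
$Z_P:=Z_P(x)$ is at distance $O(\delta)$ from $H^\perp$. These vectors have the
same length. Hence for $P,P'\in I$ there is $\lambda\in S^1$ with
$\abs{Z_{P'}-\lambda Z_P}=O(\delta)$. Multiplication by $\lambda$ on $\lie{p}_x$ is
induced by an element of the stabilizer of $x$ and preserves the complex subspace
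$E_P(x)$. Therefore the map $S_{\lambda Z_P}$ from~\eqref{Kernel} has the same
kernel and the same singular values as $S_{Z_P}$. Its rank does not depend on $x$,
so its non-zero singular values are bounded from below on $K$. It follows that
the spaces $E_P(x)$, $P\in I$, which have equal dimension, are at distance
$O(\delta)$ from each other.

Project one of them orthogonally into $H$. Since $E_P(x)\perp\mbb{C}Z_P$, the image
is a complex subspace $E\subset H$ at distance $O(\delta)$ from every $E_P(x)$,
$P\in I$. Lemma~\ref{GeneralHeights}(3) and the choice of $w_P$ give
\begin{equation*}
\tr_EL(y_P)=O(\delta^2)\quad\text{and}\quad\tr_EL(w_P)\geq c-O(\delta)
\end{equation*}
with $c>0$. Thus $\tr_EL(u_P)>0$ for all $P\in I$ as soon as $\delta$ is smaller
than a constant $\delta_K$. Consequently, $\sum p_PL(u_P)$ is positive on some
$\xi\in H$. For any $\xi_1\notin H$ the form $\sum p_PL_s(u_P)$ is then positive
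definite on the span of $\xi$ and $\xi_1$ if $s$ is large. This
proves~\eqref{Hyp}, and hence $\kappa(\Gamma)\geq2$.

The last assertion follows from Proposition~\ref{UpperBound}, together with the
theorem of Greene and Wu in the case $r=1$.
\end{proof}

\begin{rem}
An orthogonal group of signature $(2,n)$ has rational rank at most two, and
exactly two if $n\geq5$. For example, the $19$--dimensional period space of
polarized K3 surfaces of any given degree is $17$--complete and not
$16$--complete.
\end{rem}

\section{Applications}

Throughout this section we put $k:=g$ in the situation of
Theorem~\ref{Symplectic}, and $k:=\min\{r,2\}$ otherwise. We denote by $\Phi$ the
$\Gamma$--exhaustion with $k$ positive Levi eigenvalues obtained above.

\subsection{Dolbeault cohomology}

The following theorem holds for arbitrary analytic sheaves, without any condition
on their behavior at the boundary.

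\begin{thm}
For every coherent analytic sheaf $\mathcal{F}$ on the complex space $X$ we have
$H^b(X,\mathcal{F})=0$ for $b>n-k$. If $k=r$, this bound is sharp. In particular,
the analytic cohomological dimension of $\mathcal{A}_g$ is $g(g-1)/2$.
\end{thm}

\begin{proof}
Let $\rho\colon X'\to X$ be the finite map given by a torsion-free normal subgroup
of finite index. Averaging shows that $\mathcal{F}$ is a direct summand of
$\mathcal{F}\otimes\rho_*\mathcal{O}_{X'}=\rho_*\rho^*\mathcal{F}$. Since $X'$ is
$(n-k)$--complete, Theorem~\ref{AG} gives the vanishing. If $k=r$, the direct
image of the sheaf $\Omega^a$ from Proposition~\ref{UpperBound} has non-zero
cohomology in degree $n-r$.
\end{proof}

\subsection{The topology of subvarieties}

Hamm proved in~\cite{Ham} that a $q$--complete complex space of dimension $e$ has
the homotopy type of a CW complex of dimension at most $e+q$. Closed analytic
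subsets of a $q$--complete manifold are $q$--complete. Hence we obtain an analogue
of the Andreotti--Frankel theorem.

\begin{thm}
Let $\Gamma$ be torsion-free. Then every closed analytic subset of $X$ of
codimension $c$ has the homotopy type of a CW complex of dimension at most
$2n-k-c$. For a level cover of $\mathcal{A}_g$ this bound is $g^2-c$.
\end{thm}

For $c=0$ and $k=r$ this is the dimension given by Borel and Serre. For $c<k$ it is
smaller than the real dimension of the subset.

\subsection{Levi-flat hypersurfaces and curves of rank one}

Finally, the function $\Phi$ restricts compact subsets of $X$ which need not be
analytic.

\begin{thm}\label{MaxPrinciple}
Let $\Gamma$ be torsion-free and let $A\subset X$ be compact and non-empty. Then
there is a point of $A$ through which $A$ contains no germ of a complex
submanifold of codimension less than $k$. In particular, if $r\geq2$, then $X$
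contains no smooth compact Levi-flat real hypersurface without boundary.
\end{thm}

\begin{proof}
Take a point where $\Phi|_A$ is maximal. The Levi form of $\Phi$ is negative
semi-definite on the tangent space of every such germ through this point. That
tangent space therefore has codimension at least $k$. A Levi-flat hypersurface is
foliated by complex submanifolds of codimension one, whence the second claim.
\end{proof}

Theorem~\ref{MinimalDiscs} contains more information than the number of positive
eigenvalues. For a family of Abelian varieties over a curve, the derivative of the
period map is a symmetric matrix whose rank is the rank of the Kodaira--Spencer
map.

\begin{thm}
Let a holomorphic family of principally polarized Abelian varieties over a compact
Riemann surface $C$ be given. If its Kodaira--Spencer map has rank at most one at
every point, then the family is isotrivial.
\end{thm}

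\begin{proof}
Let $\Phi$ be the function of Theorem~\ref{MinimalDiscs} for $\Sp_{2g}(\mbb{Z})$.
Its pull-back by the period map is a smooth function on $C$. This function is
subharmonic, and strictly so wherever the derivative of the period map is
non-zero. Since $C$ is compact, it is constant. Hence the derivative of the period
map vanishes identically.
\end{proof}

\begin{rem}
The rank cannot be increased to two, as is shown by the compact Shimura curves
which parameterize Abelian surfaces with quaternionic multiplication.
\end{rem}

\end{document}
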